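\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\PP}{{\bf P}}
\newcommand{\OO}{{\cal O}}
\newcommand{\ord}{\mathop{\rm ord}\nolimits}
\newcommand{\Pic}{\mathop{\rm Pic}}
\newcommand{\Bir}{\mathop{\rm Bir}}
\newcommand{\Disc}{\mathop{\rm Disc}}

\begin{document}

\title{Birational rigidity of cubic surface bundles\\
in arbitrary dimension and characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In characteristic zero, a smooth variety fibered into minimal cubic surfaces over a base of any dimension is shown to be birationally rigid if it satisfies the $K^2$-condition. Nothing is assumed about the degenerate fibers. In particular, every smooth divisor of bidegree $(m,3)$ in $\PP^r\times\PP^3$ with $5m\geq 6(r+1)$ is birationally rigid. In every positive characteristic we prove an analogue of Sarkisov's theorem for cubic surface fibrations with arbitrary singularities, in which the moduli divisor plays the role of the discriminant. Both results come from one determinant inequality.
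\end{abstract}

\section*{Introduction}

A Fano fibration with birationally rigid generic fiber is expected to have no other Mori fiber structure once it is twisted enough over its base. Sarkisov proved this for conic bundles over a base of any dimension \cite{Sa}. For Del Pezzo surfaces of degree at most 3 over $\PP^1$ it was conjectured by Iskovskikh \cite{Is} and proved by Pukhlikov \cite{P96,P98}, with twisting measured by the $K^2$-condition. Degree 3 is the hardest case. The proof in \cite{P96} goes through the configurations of lines on a fiber, and it assumes that a singular fiber has one node with six lines through it; see also \cite[Theorem 22]{BCZ}.

Over a base of higher dimension no such assumption is possible. As the dimension grows, even a general family acquires non-normal, reducible and non-reduced fibers, and finally ceases to be flat. Pukhlikov's rigidity theorems over higher-dimensional bases \cite{P15,P23} require all fibers to have log canonical threshold at least 1, which excludes cubic surfaces. Degeneration methods prove stable irrationality for very general Del Pezzo fibrations over projective spaces \cite{KO}, but do not describe birational maps.

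In this paper we prove the cubic case of Iskovskikh's conjecture over a base of any dimension, with no condition on the fibers. The numerical bound is the same as in \cite{P96}. We also prove a rigidity theorem in every characteristic $p>0$, including 2 and 3. It needs more twisting, but allows arbitrary singularities of the total space and does not use the minimal model program. We do not treat degrees 1 and 2, and we do not know whether the $K^2$-condition itself suffices in characteristic $p$.

We do not resolve a maximal singularity. Instead we rescale the linear coordinates until its centre is contained in no plane. This always happens on a model which is again a cubic, and on that model the singularity is easy to estimate. The estimates at different places of the base are then added up by the product formula, applied to the determinant of a basis of forms of large degree.

Several ingredients come from earlier work. Changing the model of a cubic by weights is the technique of Corti \cite{Co} and Koll\'ar \cite{Ko}. Averaging a valuation over a basis is the idea behind the $\delta$-invariant of Fujita and Odaka \cite{FO}, which Codogni and Patakfalvi applied to families \cite{CP}. Our local estimate in characteristic zero can be read as a version, for degenerating cubics, of the bound $\delta\geq 3/2$ of Abban and Zhuang \cite{AZ}, although no result on K-stability is used. The Frobenius argument is modelled on Patakfalvi's proof of semipositivity \cite{Pa}.

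Section 1 introduces the two twisting conditions. In Section 2 we state the theorem and reduce it to one inequality. Section 3 treats the generic fiber, following Manin \cite{Ma}. Sections 4--6, on singularities lying over proper subvarieties of the base, contain the new part of the proof.

\section{Varieties fibered into cubic surfaces}

The ground field $k$ is algebraically closed. Let $\pi\colon V\to S$ be a surjective morphism of projective varieties, $\dim S=r\geq1$, and put $K=k(S)$. We always assume that the generic fiber is a smooth cubic surface
$$
Y=\{F=0\}\subset\PP^3_K,\qquad \Pic Y={\bf Z}K_Y.
$$
Put $R=\bigoplus R_j=K[x_0,\dots,x_3]/(F)$. Elements of $R_j$ are called forms of degree $j$. For a valuation $w$ of $k(V)=K(Y)$ and $G\in R_j$ we write $w(G)=w(G/x_0^j)$. In the chart $x_0=1$ put
$$
\omega=\frac{dx_1\wedge dx_2}{\partial F/\partial x_3}.
$$
The divisor of $\omega$ on $Y$ is $-\{x_0=0\}$. Fix also a non-zero rational $r$-form $\omega_S$ on $S$. Then $\omega\wedge\omega_S$ is a non-zero rational form of top degree on $V$.

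\subsection*{The $K^2$-condition}

We call $V$ a {\it smooth cubic bundle} if $V$ and $S$ are smooth and $V$ is a divisor of class $3L+\pi^*B$ in $\PP({\cal E})$. Here ${\cal E}$ is locally free of rank 4 on $S$, $L$ is the tautological class, with $\pi_*\OO_{\PP({\cal E})}(L)={\cal E}$, and $B$ is a divisor on $S$. Flatness is not required. With $E=c_1({\cal E})$ we have $K_V=-L+\pi^*(K_S+E+B)$. On $V$ we have $\pi_*L^2=3[S]$ and $\pi_*L^3=3E+B$. Hence for every ${\bf R}$-divisor $N$ on $S$
\begin{equation}\label{K2}
-\pi_*\left(K_V^2\cdot(L+\pi^*N)\right)=6K_S+3E+5B-3N.
\end{equation}

{\bf Definition.} A smooth cubic bundle satisfies the {\it $K^2$-condition} if there is an $N$ such that $L+\pi^*N$ is nef on $V$ and the class (\ref{K2}) is pseudo-effective.

\medskip
For $S=\PP^1$ this says that $K_V^2$ is not in the interior of the Mori cone, which is the usual form of the condition \cite[Definition 21]{BCZ}. Taking $N=0$ gives the inequality $5m\geq12-3(a_1+a_2+a_3)$ of \cite{P96}.

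\subsection*{The moduli divisor}

Let $I$ run through the homogeneous ${\rm SL}_4$-invariants of cubic forms over $k$ of positive degree. For a divisorial valuation $v$ of $K$ put
$$
\iota(v)=\min_I\frac{v(I(F))}{\deg I}.
$$
The minimum is attained on a finite set of generators. It is finite because the discriminant $\Disc$, of degree 32, does not vanish at $F$. For a normal projective variety $T$ with a birational morphism $T\to S$, the {\it moduli divisor} is
$$
{\cal M}_T=-\sum_{D\subset T}\iota(\ord_D)\,D.
$$
Up to ${\bf Q}$-linear equivalence it depends only on $Y$. Adding $\frac1{32}\mathop{\rm div}\Disc F$ makes it effective. A Weil ${\bf Q}$-divisor on $T$ is called pseudo-effective if its sum with every ample ${\bf Q}$-divisor is ${\bf Q}$-linearly equivalent to an effective one.

\section{Statement of the main theorem.\protect\\ Reduction to an inequality}

{\bf Theorem.} {\it Assume that one of the following holds:

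{\rm (A)} $\mathop{\rm char}k=0$, and $V$ is a smooth cubic bundle satisfying the $K^2$-condition;

{\rm (B)} $\mathop{\rm char}k=p>0$, and $4K_T+{\cal M}_T$ is pseudo-effective for every normal projective $T$ with a birational morphism $T\to S$.

Let $\pi'\colon V'\to S'$ be a morphism of normal projective varieties with $\pi'_*\OO_{V'}=\OO_{S'}$, whose generic fiber $W$ has positive dimension and ample ${\bf Q}$-Cartier anticanonical class. Let $\chi\colon V\dashrightarrow V'$ be birational. Then:

{\rm (i)} there is a dominant map $\psi\colon S\dashrightarrow S'$ with $\pi'\circ\chi=\psi\circ\pi$;

{\rm (ii)} if $W$ is ${\bf Q}$-factorial and terminal of Picard number one, in particular if $\pi'$ is a Mori fiber space, then $\psi$ is birational and $W\cong Y$.}

\medskip
When these conclusions hold we say that $V/S$ is {\it birationally rigid}.

\medskip
{\bf Corollary 1.} {\it Under {\rm (A)} or {\rm (B)}, the variety $V$ is not birational to a conic bundle, and so is not rational. Every birational automorphism of $V$ descends to $S$, so that there is an exact sequence $1\to\Bir Y\to\Bir V\to\Bir S$.}

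\medskip
This is immediate from (i). The following examples are verified at the end of Section 6.

\medskip
{\bf Corollary 2.} {\it The following fibrations are birationally rigid:

{\rm (i)} in characteristic $0$, every smooth divisor of bidegree $(m,3)$ in $\PP^r\times\PP^3$ with $5m\geq6(r+1)$;

{\rm (ii)} in characteristic $p$, a general divisor of bidegree $(m,3)$ with $m\geq4(r+1)$;

{\rm (iii)} in characteristic $p$, the threefold $s_0^qF_0+s_1^qF_1=0$ in $\PP^1\times\PP^3$, where $F_0,F_1$ are general cubic forms and $q\geq8$ is a power of $p$. This threefold is universally homeomorphic to a smooth rational one.}

\medskip
{\bf Remark.} In (i) rigidity fails for $m\leq r$, as the projection to $\PP^3$ shows. The range $r+1\leq m<\frac65(r+1)$ is not covered here. For $r\leq4$ it consists of the single value $m=r+1$.

\subsection*{The Noether--Fano inequality}

Identify $k(V')$ with $k(V)$ by $\chi$. Fix an ample divisor on $W$. A prime divisor $P$ of $W$ has a degree $d_P>0$ and defines a valuation $w_P$ of $k(V)$. Put $\kappa_P=\ord_P(\omega\wedge\omega_S)$. Then
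\begin{equation}\label{prod}
\sum_Pd_Pw_P(f)=0\quad(f\in k(V)^*),\qquad \sum_Pd_P\kappa_P=\deg K_W<0.
\end{equation}

A {\it mobile system of degree $n$} is a non-zero finite-dimensional $k$-subspace $M\subset R_n$ whose members have no common curve on $Y$. Write $w(M)$ for the minimum of $w$ on $M$. We call $M$ {\it canonical} if $w(M)\leq n\ord_w(\omega\wedge\omega_S)$ for every divisorial valuation $w$ trivial on $K$. For $n\geq1$ this means that the pair $(Y,\frac1nM)$ is canonical.

Since $\Pic Y={\bf Z}K_Y$, any non-zero finite-dimensional $k$-subspace $U\subset k(V)$ becomes a mobile system $M$ after multiplication by a rational function. Its degree $n$ is zero exactly when all ratios of elements of $U$ lie in $K$. The number $-\sum d_Pw_P(M)$ is the degree of the moving part of the linear system defined by $U$ on $W$. By Proposition \ref{untwist} below, we can make $M$ canonical by composing $\chi$ with an element of $\Bir Y$. This does not affect the assertions of the Theorem.

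\begin{prop}\label{main}
Under {\rm (A)} or {\rm (B)}, every canonical mobile system $M$ of degree $n\geq1$ satisfies
$$
\sum_Pd_P\left(\kappa_P-\frac1nw_P(M)\right)\geq0.
$$
\end{prop}

{\bf Deduction of the Theorem.} (i) Let $U$ come from a very ample system on $S'$. If $n\geq1$, the sum in Proposition \ref{main} equals $\deg K_W<0$. So $n=0$, that is, $k(S')\subset K$.

(ii) Choose $n'$ with $-n'K_W$ very ample. Write a basis of its sections as $f_i(\omega\wedge\omega_S)^{-n'}$, and let $U$ be the $k$-span of the $f_i$. By (i), a prime divisor $C$ of $Y$ gives a valuation trivial on $k(S')$. Its discrepancy over $W$ is
$$
a_C=\ord_C\omega-\frac1{n'}\ord_C(U).
$$
We have $a_C\geq0$, with equality only if $C$ is a divisor of $W$. Taking classes on $Y$ gives $-nK_Y=-n'K_Y+n'\sum a_CC$, so $n\geq n'$. On the other hand, Proposition \ref{main} gives $(1-n'/n)\deg K_W\geq0$. Hence $n=n'$, and every prime divisor of $Y$ is a prime divisor of $W$.

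Suppose that some prime divisor $P$ of $W$ is not a divisor of $Y$. Since $P$ is ample, the functions with poles only along $P$ generate the field $k(V)$. But they have no poles on $Y$, so they lie in $K$, a contradiction. Thus $Y$ and $W$ have the same prime divisors. They therefore have the same field of regular functions, $K=k(S')$, and the same anticanonical ring. Q.E.D.

\section{Maximal points of the generic fiber}

Over a perfect field the following is the theorem of Segre and Manin \cite{Ma}. We include the proof because $K$ may be imperfect.

\begin{prop}\label{untwist}
Every mobile system is transformed into a canonical one by an element of $\Bir Y$.
\end{prop}

{\bf Proof.} Let $M$ have degree $n$. Multiplicities do not increase when closed points of a regular surface are blown up. So, if $M$ is not canonical, it has multiplicity $m_y>n$ at a closed point $y\in Y$. It suffices to lower the degree in this case.

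Let $d=\deg y$, and let $Y_1\to Y$ be the blow up of $y$, with exceptional curve $C$. Let $H$ be the hyperplane class. The class $D=nH-m_yC$ is nef, so $dm_y^2\leq3n^2$ and $d\leq2$. The class $-K_{Y_1}=H-C$ lies strictly between the nef classes $H$ and $D/n$, so it is ample. Over $\overline K$, the surface $Y_1$ is the blow up of a scheme of length at most 2, and has at worst one $A_1$ point. It is thus a Del Pezzo surface of degree $3-d$ with Du Val singularities. In any characteristic, $|-dK_{Y_1}|$ then defines a finite morphism of degree 2 onto a plane or a quadric cone \cite{De}.

This morphism is not purely inseparable, since otherwise the negative curve $C$ would be the full inverse image of an ample curve. Let $\varrho$ be its Galois involution. The class $D+\varrho^*D$ is proportional to $K_{Y_1}$. So the transformed system has degree
$$
\frac{2(3n-dm_y)}{3-d}-n<n.
$$
Q.E.D.

\section{Vertical singularities I.\protect\\ The adapted model}

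We begin the proof of Proposition \ref{main}. If $w_P$ is trivial on $K$, then its term in the sum is non-negative, because $M$ is canonical. Otherwise we call $P$ {\it vertical}. Then $w_P|_K=e_Pv$, where $e_P\geq1$ and $v$ is a normalized valuation of $K$, divisorial by Abhyankar's inequality. Put $n_v=\sum e_Pd_P$, summing over the finitely many $P$ above $v$. From now on we consider only those $v$ with $n_v>0$. For a function $c(v)$ with finite support we write
$$
\int c=\sum_vn_vc(v).
$$
By (\ref{prod}) we have the product formula $\int v(f)=0$ for $f\in K^*$.

Above each $v$ choose one $P$ minimizing $(\kappa_P-\frac1nw_P(M))/e_P$, and put
$$
e=e_P,\qquad w=w_P/e,\qquad\kappa=\kappa_P/e.
$$
Thus $w$ extends $v$. The dependence on $v$ will not be shown. For a non-zero form $G$ of degree $j\geq1$ put $\langle G\rangle=\frac1j\int w(G)$. Fix $G_1,G_2\in M$ with no common curve, and let
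$$
\theta=\min(\langle G_1\rangle,\langle G_2\rangle).
$$
The vertical terms in Proposition \ref{main} add up to at least $\int(\kappa-\frac1nw(M))\geq\int\kappa-\theta$. So it remains to prove that
\begin{equation}\label{goal}
\theta\leq\int\kappa.
\end{equation}

For all but finitely many $v$, the centre of $v$ on $S$ is a divisor, the cubic $F=0$ has smooth reduction, and $P$ is that reduction. We call these $v$ {\it ordinary}.

\subsection*{Base change}

Fix $v$, with valuation ring $\OO_v$ and uniformizer $\tau$.

\begin{lem}\label{base}
There are a finite extension $K_1$ of the completion of $K$ at $v$, with valuation ring $\OO_1$ and residue field $k_1$, and an extension of $w$ to $K_1(Y)$, which has the same value group as $K_1$ and whose residue field is a regular extension of $k_1$. Let $o$ be the $w$-value of $\omega$ with respect to a generator of $\Omega^2_{\OO_w/\OO_1}$. Then
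$$
\kappa\geq\ord_v\omega_S+o.
$$
In characteristic zero one can take $K_1=k_1((\tau^{1/e}))$, and
$$
\kappa=\ord_v\omega_S+1-\frac1e+o.
$$
\end{lem}

{\bf Proof.} Realize $P$ as the support of the special fiber of a regular affine scheme ${\cal U}$, flat and of finite type over $\OO_v$, whose generic fiber is open in $Y$. We use the reduced fiber theorem \cite[Lemma 2.13]{dJ}: after a finite extension of the completion of $\OO_v$, the normalized base change ${\cal U}_1$ is smooth over the base at the generic points of its special fiber. A further unramified extension makes the components of that fiber geometrically irreducible. Any one of them gives the extension of $w$.

The order of $\omega$ in the relative dualizing sheaf $\omega_{{\cal U}/\OO_v}$ is $\kappa-\ord_v\omega_S$. This invertible sheaf commutes with flat base change, and by duality for the normalization its pull-back contains $\omega_{{\cal U}_1/\OO_1}$. This proves the inequality.

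In characteristic zero we have $\tau=z^e$ \'etale locally at $P$, with $z$ a uniformizer. Thus adjoining $\tau^{1/e}$ makes the fiber reduced, and $d\tau=ez^{e-1}dz$ gives the equality. Q.E.D.

\medskip
Fix a uniformizer $\tau_1$ of $K_1$. For $\eta\in v(K_1^*)$, the symbol $\tau^\eta$ will denote the power of $\tau_1$ of value $\eta$. In characteristic zero we take $\tau_1=\tau^{1/e}$.

\subsection*{The lattice of a valuation}

Let $\Lambda'$ be an $\OO_1$-lattice in the space of linear forms over $K_1$, with basis $y'_0,\dots,y'_3$. Put $\delta(\Lambda')=-v(\det(\partial y'_i/\partial x_j))$, and let $\mu(\Lambda')$ be the least value of the coefficients of $F$ written in the variables $y'_i$. Since $K_1$ is complete,
$$
\Lambda=\{y\mid w(y)\geq0\}
$$
is a lattice. Let $y_0,\dots,y_3$ be a basis of it, and put
$$
\delta=\delta(\Lambda),\qquad\mu=\mu(\Lambda),\qquad\widetilde F=\tau^{-\mu}F\in\OO_1[y_0,\dots,y_3].
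$$
The {\it adapted model} is ${\cal Y}=\{\widetilde F=0\}\subset\PP^3_{\OO_1}$. Let $Y_0$ be its special fiber and $\Gamma\subset Y_0$ the centre of $w$.

The residues of the $y_i/x_0$ are linearly independent over $k_1$ and lie in a regular extension of $k_1$. So $\Gamma$ is geometrically integral and lies in no plane over $\overline{k_1}$. It is therefore a surface of degree 2 or 3, or a curve of degree at least 3.

The fiber $Y_0$ is smooth at the generic point of $\Gamma$. For a surface this is clear from the degree. If $Y_0$ were singular along a curve $\Gamma$, it would contain all secant lines of $\Gamma$, and these fill $\PP^3$. Let $Q$ be the component of $Y_0$ containing $\Gamma$. It is a geometrically integral quadric or cubic. Let $w^\circ$ be the valuation of $Q$, normalized to extend $v$. Since $Q$ lies in no plane, $w^\circ=w$ on linear forms.

\begin{prop}\label{adapt}
There is a number $\alpha\geq0$ such that $o=\delta-\mu+\alpha$ and
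$$
w(G)\leq w^\circ(G)+j\alpha\qquad\mbox{for all }G\in R_j.
$$
\end{prop}

{\bf Proof.} By the change of variables formula for the Poincar\'e residue, $\omega$ is the product of a constant of value $\delta-\mu$, the function $y_0/x_0$, and a generator of $\omega_{{\cal Y}/\OO_1}$ at $\Gamma$. So $o=\delta-\mu+\alpha$, where $\alpha$ is $v(\tau_1)$ times the discrepancy of $w$ over ${\cal Y}$. If $\Gamma=Q$, then $\alpha=0$ and $w=w^\circ$.

Let $\Gamma$ be a curve. Then $w$ is obtained from the two-dimensional regular local ring $\OO_{{\cal Y},\Gamma}$ by blowing up its successive centres, say $l$ times. The last exceptional divisor has multiplicity one in the special fiber. So each centre lies on only one component of the special fiber, and $\alpha=l\,v(\tau_1)$.

Write $G/y_0^j=\tau^{w^\circ(G)}f$. Then $f$ is a local equation of the closure of the curve $\{G=0\}$. The special fiber of this closure has degree $3j$, and $\deg\Gamma\geq3$. Hence $f$ has multiplicity at most $j$ at $\Gamma$, and so do its strict transforms at the later centres. This gives $w(f)\leq jl\,v(\tau_1)$. Q.E.D.

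\subsection*{The case of a quadric}

If $Q=Y_0$, put $\lambda=0$ and $\Lambda_0=\Lambda$. Otherwise $Y_0=Q+\Pi$, where $\Pi$ is a plane. Then write
\begin{equation}\label{thick}
\widetilde F=\ell g-\tau^\lambda c,
\end{equation}
where $\ell,g,c\in\OO_1[y_0,\dots,y_3]$, the forms $\ell$ and $g$ reduce to equations of $\Pi$ and $Q$, and $\lambda>0$ is as large as possible. The maximum exists because $\lambda\leq v(\Disc\widetilde F)$. By maximality, the reductions satisfy $\bar c\notin(\bar\ell,\bar g)$.

For $\eta\in v(K_1^*)$ with $0\leq\eta\leq\lambda$, put $\Lambda_\eta=\Lambda+\OO_1\tau^{-\eta}\ell$. By (\ref{thick}),
\begin{equation}\label{eta}
\delta(\Lambda_\eta)=\delta+\eta,\qquad\mu(\Lambda_\eta)\geq\mu+\eta.
\end{equation}

At an ordinary $v$ we take for $K_1$ the completion of $K$. Then $w^\circ=w$ and $\delta=\mu=\alpha=\lambda=0$.

\section{Vertical singularities II.\protect\\ The determinant inequality}

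Let ${\cal R}_j$ be the part of degree $j$ of $\OO_1[y_0,\dots,y_3]/(\widetilde F)$. It is a lattice in $R_j\otimes K_1$, and $w^\circ\geq0$ on it.

\begin{lem}\label{plane}
Let $\lambda>0$. There is an irreducible curve $\Gamma_0\subset\Pi$ with the following property. If $G\in{\cal R}_j\setminus\tau_1{\cal R}_j$ and $w^\circ(G)>0$, then $\bar G|_\Pi$ is non-zero and vanishes along $\Gamma_0$ to order at least $w^\circ(G)/\lambda$.
\end{lem}

{\bf Proof.} The quadric $Q$ is projectively normal and $\bar c\notin(\bar\ell,\bar g)$. So $Q\cap\Pi$ has a component $\Gamma_0$ with
$$
\ord_{\Gamma_0}(\bar\ell|_Q)-\ord_{\Gamma_0}(\bar c|_Q)\geq1.
$$
The ring $\OO_{{\cal Y},\Gamma_0}$ is excellent of dimension two. It is normal, since the generic fiber of ${\cal Y}$ is smooth and its special fiber is reduced. We use Mumford's rational intersection numbers on its spectrum \cite{Mu}. They are non-negative for effective divisors without common components, and are given by lengths when one divisor is principal.

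Put $l=\lambda/v(\tau_1)$. By (\ref{thick}), $\mathop{\rm div}g=lQ+Z$, where $Z$ is the cycle of the scheme $\{g=c=0\}$, which is flat over $\OO_1$. Therefore
$$
\ord_{\Gamma_0}(\bar\ell|_Q)=l(Q\cdot\Pi)+(Z\cdot\Pi),
$$
$$
(Z\cdot\Pi)\leq(Z\cdot(Q+\Pi))=\ord_{\Gamma_0}(\bar c|_Q).
$$
So $(Q\cdot\Pi)\geq1/l$. The reduction $\bar G$ is non-zero and vanishes on $Q$, hence it does not vanish on $\Pi$. Finally,
$$
\ord_{\Gamma_0}(\bar G|_\Pi)=(\mathop{\rm div}G\cdot\Pi)\geq\frac{w^\circ(G)}{v(\tau_1)}\,(Q\cdot\Pi)\geq\frac{w^\circ(G)}{\lambda}.
$$
Q.E.D.

\medskip
Given a $K$-basis $\{U_i\}$ of $R_j$, lift it to polynomials and add the products of $F$ with the monomials of degree $j-3$. Let $\Delta\in K^*$ be the determinant of this family with respect to the monomials of degree $j$ in $x_0,\dots,x_3$.

\begin{lem}\label{det}
We have
$$
\sum_iw^\circ(U_i)\leq v(\Delta)+\frac{j^3}6(3\delta-\mu+\lambda)+O(j^2).
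$$
The error term does not depend on the basis, and is zero for ordinary $v$.
\end{lem}

{\bf Proof.} Define $\widetilde\Delta$ in the same way, using $\widetilde F$ and the variables $y_i$. Up to a unit, it is the determinant of $\{U_i\}$ with respect to a basis of ${\cal R}_j$. The determinant of the $j$-th symmetric power of a $4\times4$ matrix is the $\binom{j+3}4$-th power of its determinant. Thus
$$
v(\widetilde\Delta)=v(\Delta)+\left(\binom{j+3}4-\binom j4\right)\delta-\binom j3\mu.
$$

By the theory of elementary divisors, ${\cal R}_j$ has a basis $\{U_i^*\}$ such that $w^\circ(\sum c_iU_i^*)=\min(v(c_i)+w^\circ(U_i^*))$ for all $c_i\in K_1$. Expanding the determinant gives
$$
\sum w^\circ(U_i)\leq v(\widetilde\Delta)+\sum w^\circ(U_i^*).
$$
If $\lambda=0$, the last sum is zero. Let $\lambda>0$ and let $t\geq1$ be an integer. The elements $U_i^*$ with $w^\circ(U_i^*)>(t-1)\lambda$ have linearly independent reductions, which vanish on $Q$. Their restrictions to $\Pi$ are therefore independent. By Lemma \ref{plane} these restrictions vanish along $\Gamma_0$ to order at least $t$. So there are at most $\binom{j-t+2}2$ such elements, and none for $t>j$. Summing over $t$ gives $\sum w^\circ(U_i^*)\leq\lambda\binom{j+2}3$. Q.E.D.

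\medskip
A {\it free set} is a finite set $\Phi$ of non-zero forms of the same positive degree with no common zero on $Y_{\overline K}$. Put $\langle\Phi\rangle=\min_{G\in\Phi}\langle G\rangle$, and define $\langle\Phi\rangle^\circ$ in the same way using $w^\circ$. The ring $R$ is a finite module over $K[\Phi]$. Multiplying finitely many homogeneous generators by monomials in $\Phi$, we see that each $R_i$ is spanned by forms $U$ with
\begin{equation}\label{span}
\int w(U)\geq i\langle\Phi\rangle-C,\qquad\int w^\circ(U)\geq i\langle\Phi\rangle^\circ-C,
\end{equation}
where $C$ does not depend on $i$.

\begin{prop}\label{key}
For every free set $\Phi$,
$$
\theta+\frac12\langle\Phi\rangle^\circ\leq\int\left(\alpha+\frac{3\delta-\mu+\lambda}6\right).
$$
\end{prop}

{\bf Proof.} The forms $G_1,G_2$ are a regular sequence in $R$, so $R$ is free over $K[G_1,G_2]$. For each $i$, choose among the forms (\ref{span}) a lift of a basis of $(R/(G_1,G_2))_i$. For large $i$ it has $3n^2$ elements. The products $G_1^aG_2^bU$ of degree $j$, with $U$ one of the chosen forms, are a basis of $R_j$.

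In this basis the degrees of the factors $G_1^aG_2^b$ add up to
$$
\sum_{0\leq t\leq j/n}3n^2(t+1)\,tn+O(j^2)=j^3+O(j^2).
$$
As $\dim R_j=\frac32j^2+O(j)$, the degrees of the factors $U$ add up to $\frac12j^3+O(j^2)$. By Proposition \ref{adapt}, $\frac1n\int w^\circ(G_i)\geq\theta-\int\alpha$ for $i=1,2$. So the sum of $\int w^\circ$ over the basis is at least
$$
j^3\left(\theta-\int\alpha+\frac12\langle\Phi\rangle^\circ\right)+O(j^2).
$$
Now sum Lemma \ref{det} over $v$ with the weights $n_v$, use $\int v(\Delta)=0$, and let $j\to\infty$. Q.E.D.

\section{Vertical singularities III.\protect\\ End of the proof}

\subsection*{Case (A): smoothness bounds the weights}

Take $x_0,\dots,x_3$ to be a rational frame of ${\cal E}$. Represent our classes by the divisors $L=\mathop{\rm div}x_0$, $E=\mathop{\rm div}(x_0\wedge\dots\wedge x_3)$ and $K_S=\mathop{\rm div}\omega_S$. Scale $F$ so that its product $F'$ with a local equation of $B$ is a local equation of $V$.

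Fix $v$, and let $\xi$ be the generic point of its centre on $S$. Let
$$
A=1+\ord_v\omega_S-v(K_S)
$$
be the log discrepancy of $v$, a positive integer, and put $\sigma=A-1/e\geq0$. Lemma \ref{base} and Proposition \ref{adapt} give
\begin{equation}\label{kappa}
\kappa=v(K_S)+\sigma+\delta-\mu+\alpha.
\end{equation}
Let $\Lambda^V$ be the $\OO_1$-lattice spanned by a frame of ${\cal E}$ at $\xi$. Points of $\PP^3(\overline{K_1})$ will be written in a basis of $\Lambda^V$, with integral coordinates one of which is a unit.

\begin{lem}\label{smooth}
There is no point $z$ such that $v(F'(z))>A$ and $v(\partial_iF'(z))\geq A$ for $i=0,\dots,3$.
\end{lem}

{\bf Proof.} The conditions do not depend on the basis of $\Lambda^V$, so we use a frame of ${\cal E}$. Let $\partial$ be a vector field on $S$, regular at $\xi$. The determinant of the map $\Omega_S\otimes\OO_v\to\Omega_{\OO_v}$ has value $A-1$. Hence $\tau^{A-1}\partial$ preserves $\OO_v$, its completion, and all finite unramified extensions of the completion.

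Extend $D=\tau^A\partial$ to $\overline{K_1}$, whose elements are Puiseux series in $\tau$. By the previous paragraph, $v(Df)\geq v(f)$ for all $f$, and $v(Df)>0$ if $f$ is integral. If $z$ is as in the statement, then the identity
$$
D(F'(z))=\tau^A(\partial F')(z)+\sum_i\partial_iF'(z)\,Dz_i
$$
shows that $v((\partial F')(z))>0$. This holds for every $\partial$. So the reduction of $z$ is a singular point of $V$ over $\xi$, a contradiction. Q.E.D.

\medskip
For a lattice $\Lambda'$, choose a basis $z_i$ of $\Lambda^V$ such that the $\tau^{-b_i}z_i$ are a basis of $\Lambda'$, with $b_0\leq b_1\leq b_2\leq b_3$. We call the $b_i$ the {\it weights} of $\Lambda'$. Put $\nu(\Lambda')=\mu(\Lambda')+v(B)$. Then $\delta(\Lambda')=v(E)+\sum b_i$, and the coefficient of $z_iz_jz_l$ in $F'$ has value at least $\nu(\Lambda')-b_i-b_j-b_l$.

\begin{lem}\label{weights}
Every lattice $\Lambda'$ satisfies
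$$
{\rm (a)}\quad\nu(\Lambda')\leq2b_1+b_2+\sigma,\qquad\quad{\rm (b)}\quad\nu(\Lambda')\leq2b_0+b_3+\sigma.
$$
\end{lem}

{\bf Proof.} All these numbers lie in $\frac1e{\bf Z}$. So if (a) fails, then $\nu(\Lambda')-2b_1-b_2\geq A$. If $b_1<b_2$, take a point of the line $z_2=z_3=0$ at which $\partial_3F'=0$. If $b_1=b_2$, take a point of the plane $z_3=0$ at which $F'=\partial_3F'=0$. By the bounds on the coefficients, in both cases this point contradicts Lemma \ref{smooth}.

If $b_0=b_3$, then (b) is the same as (a). If $b_0<b_3$ and (b) fails, then the point $(1,0,0,0)$ contradicts Lemma \ref{smooth}. Q.E.D.

\begin{prop}\label{local}
Let $a_0\leq\dots\leq a_3$ be the weights of $\Lambda$, and $\nu=\nu(\Lambda)$. Then
$$
5\nu+\lambda\leq6a_0+3(a_1+a_2+a_3)+5\sigma.
$$
\end{prop}

{\bf Proof.} Let $b_i$ be the weights of $\Lambda_\lambda$, so that $\sum b_i=\sum a_i+\lambda$. The number of weights of a lattice exceeding $t$ is the minimal number of generators of its image modulo $\tau^{-t}\Lambda^V$. Since $\Lambda_\lambda$ is obtained from $\Lambda$ by adding one generator, $a_i\leq b_i$ for all $i$, and $b_1\leq a_2$.

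Put $\eta=b_0-a_0$, so that $0\leq\eta\leq\lambda$. The lattice $\Lambda_\eta=\Lambda_\lambda\cap\tau^{-\eta}\Lambda$ contains both $\Lambda$ and $\tau^{-b_0}\Lambda^V$, and the sum of its weights is $\sum a_i+\eta$. Its weights are therefore $(b_0,a_1,a_2,a_3)$. Apply Lemma \ref{weights} to $\Lambda$, to $\Lambda_\eta$, and twice to $\Lambda_\lambda$. By (\ref{eta}) we get
\begin{align*}
\nu&\leq2a_0+a_3+\sigma,&\nu+\eta&\leq2a_1+a_2+\sigma,\\
\nu+\lambda&\leq2b_0+b_3+\sigma,&\nu+\lambda&\leq2b_1+b_2+\sigma.
\end{align*}
Adding these, with the first counted twice, gives
$$
5\nu+\lambda\leq6a_0+3a_1+2a_2+3a_3+b_1+5\sigma.
$$
It remains to use $b_1\leq a_2$. Q.E.D.

\subsection*{Case (A): conclusion}

Suppose first that $N$ is a ${\bf Q}$-divisor and $L+\pi^*N$ is ample on $V$. A basis of sections of a very ample multiple is a free set $\Phi$. Since $w^\circ=w$ on linear forms, $w^\circ(L)=-a_0$. Hence $\langle\Phi\rangle^\circ\geq\int(a_0-v(N))$. Proposition \ref{key} and (\ref{kappa}) now give
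\begin{align*}
6\left(\int\kappa-\theta\right)&\geq\int\left(6v(K_S)+6\sigma+3\delta-5\mu-\lambda+3a_0-3v(N)\right)\\
&=\int v(6K_S+3E+5B-3N)\\
&\qquad+\int\left(6a_0+3(a_1+a_2+a_3)+6\sigma-5\nu-\lambda\right).
\end{align*}
As $L$ is relatively ample, this inequality extends by continuity to every ${\bf R}$-divisor $N$ with $L+\pi^*N$ nef. The last integral is non-negative by Proposition \ref{local}. The linear function $D\mapsto\int v(D)$ vanishes on principal divisors and is non-negative on effective ones, hence on pseudo-effective ones. So the $K^2$-condition implies (\ref{goal}). Q.E.D. in case (A).

\subsection*{Case (B): free sets from the Cartier operator}

Here we have no ample divisor with known numerical properties, and we construct free sets from $G_1$ and $G_2$ instead. Put
$$
\kappa'=\kappa-\ord_v\omega_S,\qquad h=\int\kappa'-\theta,\qquad\beta=\sup_\Phi\langle\Phi\rangle,
$$
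where the supremum is over all free sets. By Proposition \ref{adapt}, $\langle\Phi\rangle^\circ\geq\langle\Phi\rangle-\int\alpha$. So Proposition \ref{key} gives
\begin{equation}\label{upper}
\theta+\frac\beta2\leq\int\left(\frac32\alpha+\frac{3\delta-\mu+\lambda}6\right).
\end{equation}
In particular $\beta$ is finite.

Let $q$ be a power of $p$, and let $u,z$ be a separating transcendence basis of $K(Y)$ over $K$. Every $f\in K(Y)$ is uniquely a sum $\sum f_{ab}u^az^b$ with $0\leq a,b<q$ and $f_{ab}\in K\cdot K(Y)^q$. Write $\omega=\varphi\,du\wedge dz$, and define a $K$-linear operator by
$$
{\cal T}_q(f)=\varphi^{-q}\,(f\varphi)_{q-1,q-1}.
$$
The coefficient on the right is the Hasse derivative of $f\varphi$ of order $(q-1,q-1)$.

There is a second description. Let $s_1,\dots,s_r$ be a $p$-basis of $K$ and $ds=ds_1\wedge\dots\wedge ds_r$. Let ${\cal C}$ be the Cartier operator on top forms of $k(V)$, iterated $\log_pq$ times. Expanding in the $p$-basis $(s,u,z)$, we find
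\begin{equation}\label{cartier}
{\cal T}_q(f)=\sum_\gamma s^\gamma f_\gamma^q,\qquad f_\gamma\,\omega\wedge ds={\cal C}\left(s^{q-1-\gamma}f\,\omega\wedge ds\right),
\end{equation}
where $\gamma$ runs through $\{0,\dots,q-1\}^r$. In particular ${\cal T}_q$ does not depend on $u,z$. The same is true after extending $K$ to $\overline K$, by the Cartier operator of $Y_{\overline K}$.

Hasse derivatives in local coordinates preserve regular functions, and ${\cal T}_q$ commutes with multiplication by $q$-th powers. So, if $f\omega$ has poles of order at most $4q$ along $x_0=0$ and no others, the same holds for ${\cal T}_q(f)\omega^{\otimes q}$. Thus ${\cal T}_q$ maps $R_{4q-1}$ to $R_{3q}$.

\begin{lem}\label{frob}
There is a constant $C'$, independent of $q$ and $f$, such that, whenever ${\cal T}_qf\neq0$,
$$
\int w({\cal T}_qf)\geq\int w(f)-(q-1)\int\kappa'-C'.
$$
\end{lem}

{\bf Proof.} Fix $v$, and take for $s$ a $p$-basis of $\OO_v$. The form $f\omega\wedge ds$ is regular at $P$ exactly when $w(f)+\kappa'\geq0$. The Cartier operator preserves regular forms. So in this case $w(f_\gamma)\geq-\kappa'$ in (\ref{cartier}), and $w({\cal T}_qf)\geq-q\kappa'$. By $K$-linearity, for any $f$,
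$$
w({\cal T}_qf)\geq\lfloor w(f)+\kappa'\rfloor-q\kappa'.
$$
Rounding down loses less than 1, and loses nothing if $e=1$, which is the case for all but finitely many $v$. Q.E.D.

\begin{prop}\label{lower}
We have $\beta\geq\theta-7h$.
\end{prop}

{\bf Proof.} We use the following inequality of Takagi and Watanabe \cite[Section 4]{TW}. If ${\mathfrak a}$ is an ${\mathfrak m}$-primary ideal of multiplicity $e({\mathfrak a})$ in a two-dimensional $F$-finite regular local ring, then its $F$-pure threshold is at least $2/\sqrt{e({\mathfrak a})}$. That is, for every smaller $t>0$ and all large $q$ we have ${\mathfrak a}^{\lceil tq\rceil}\not\subset{\mathfrak m}^{[q]}$.

At each of the finitely many common zeros of $G_1$ and $G_2$ on $Y_{\overline K}$, the ideal they generate has multiplicity at most $3n^2$. Note that $8/7<2/\sqrt3$, and put
$$
c_q=\left\lceil\frac{8q}{7n}\right\rceil,\qquad i_q=4q-1-nc_q.
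$$
For large $q$ we have $i_q\geq2q$, and at every point $y\in Y(\overline K)$ some product $G_1^aG_2^b$ with $a+b=c_q$ lies outside ${\mathfrak m}_y^{[q]}$.

Choose linear forms over $\overline K$ such that $\ell_0(y)\neq0$ and $u=\ell_1/\ell_0$, $z=\ell_2/\ell_0$ are local parameters at $y$. Multiply the local equation of $G_1^aG_2^b$ by the unit $(x_0/\ell_0)\,\omega/(du\wedge dz)$. The resulting power series contains a monomial whose exponents are both less than $q$. After multiplication by a suitable monomial of degree $i_q$ in $\ell_0,\ell_1,\ell_2$, it contains $(uz)^{q-1}$. The image of this product under ${\cal T}_q$ is a form which does not vanish at $y$.

Now fix a free set $\Phi$, and let $U$ run through the forms (\ref{span}) spanning $R_{i_q}$. By linearity, the non-zero forms ${\cal T}_q(G_1^aG_2^bU)$ with $a+b=c_q$ make up a free set of degree $3q$. Lemma \ref{frob} gives
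$$
3q\beta\geq nc_q\theta+i_q\langle\Phi\rangle-(q-1)\int\kappa'-C-C'.
$$
Divide by $q$ and let $q\to\infty$. Then take the supremum over $\Phi$. We obtain
$$
3\beta\geq\frac87\theta+\frac{20}7\beta-(\theta+h),
$$
which is the assertion. Q.E.D.

\subsection*{Case (B): conclusion}

Lemma \ref{base} and Proposition \ref{adapt} give $\theta\geq\int(\delta-\mu+\alpha)-h$. Substituting Proposition \ref{lower} and then this inequality into (\ref{upper}), we get
$$
5h\geq\int\left(\delta-\frac43\mu-\frac\lambda6\right).
$$
Under a linear substitution, an invariant of degree $d$ is multiplied by the $(3d/4)$-th power of the determinant. Hence $\iota(v)+\frac34\delta(\Lambda')\geq\mu(\Lambda')$ for every lattice $\Lambda'$. For $\Lambda'=\Lambda_\lambda$, by (\ref{eta}), this yields
$$
\delta-\frac43\mu-\frac\lambda3\geq-\frac43\iota(v).
$$
Since $\lambda\geq0$, it follows that $h\geq-\frac4{15}\int\iota$.

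All but finitely many of our valuations $v$ are divisors on $S$. Choose a normal projective $T\to S$ on which all of them are divisors. For a Weil ${\bf Q}$-divisor $D$ on $T$, let $\deg D$ be the sum of its coefficients with the weights $n_v$. As before, $\deg$ vanishes on principal divisors and is non-negative on pseudo-effective ones. In particular $-\int\iota=\deg{\cal M}_T\geq0$. Therefore
$$
\int\kappa-\theta=\deg K_T+h\geq\frac14\deg(4K_T+{\cal M}_T)\geq0.
$$
This is (\ref{goal}). Proposition \ref{main} and the Theorem are proved.

\subsection*{Proof of Corollary 2}

Let $V$ be a smooth divisor of bidegree $(m,3)$. The groups $H^i(V,\OO_V(-jV))$ vanish for $i=1,2$ and $j\geq1$ in any characteristic. So the Grothendieck--Lefschetz theorem applies, and $\Pic Y={\bf Z}K_Y$. Here $E=0$ and $\deg B=m$. Taking $N=0$ in (\ref{K2}) proves (i).

For (ii), let $\iota'(v)=\iota(v)+v(B)$ be the number $\iota$ computed with a local equation $F'$ of $V$, and let $A(v)$ be the log discrepancy of $v$ over $\PP^r$. The divisor $4K_T+{\cal M}_T$ is the pull-back of $4K_{\PP^r}+B$ plus the divisor with coefficients $4(A(v)-1)-\iota'(v)$. It suffices to show that these coefficients are non-negative.

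The cubic forms at which all invariants of positive degree vanish have codimension at least two. So for general $V$ we have $\iota'(v)=0$ whenever $v$ is a divisor of $\PP^r$.

To treat exceptional $v$, we show that for general $V$ the function $f=\Disc F'$ has multiplicity at most 32 at every point of $\PP^r$. Multiplicity greater than 32 at a given point imposes one condition on the fiber over that point. With this fiber fixed, it imposes one more condition on the restriction of $F'$ to each of $r$ coordinate lines through the point. These conditions involve disjoint sets of coefficients, and they are non-trivial, as a pencil containing a smooth cubic shows. In total the codimension is at least $r+1$, which proves the claim.

Take a closed point in the centre of $v$, and a local generator $\omega_0$ of $K_{\PP^r}$ there. Since $f^{\lfloor(q-1)/32\rfloor}\notin{\mathfrak m}^{[q]}$, the iterated Cartier operator sends some regular multiple $\omega_1$ of $f^{\lfloor(q-1)/32\rfloor}\omega_0$ to $\omega_0$. The formula for this operator in a $p$-basis of $\OO_v$ gives $q(1+\ord_v\omega_0)\geq1+\ord_v\omega_1$. Letting $q\to\infty$, we get $v(f)\leq32A(v)$. For exceptional $v$ we have $A(v)\geq2$, so $\iota'(v)\leq A(v)\leq4(A(v)-1)$. This proves (ii).

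In (iii), the threefold is obtained by a purely inseparable base change from $s_0F_0+s_1F_1=0$, which is the blow up of $\PP^3$ along a smooth curve. Such a base change is a universal homeomorphism, and it preserves the Picard number of the generic fiber. A general pencil contains no form at which all invariants vanish. So $\deg{\cal M}_{\PP^1}=q\geq8$, and (B) holds. Q.E.D.

\end{document}
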